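\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Exact large time asymptotics for real moments of the parabolic Anderson model with spatially correlated noise}
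\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic Anderson model on $\RR^\ell$ driven by a Gaussian noise that is white in time and has an arbitrary spatial spectral measure. We first show that the equation has a solution if and only if its second Wiener chaos is finite. Under this condition alone, the Lyapunov exponent $\Lambda(p)$ exists at every real order $p$. Next we assume that the noise is mixing in space. Then $\Lambda$ is linear up to a critical order $p_c$ and real analytic beyond it, and for $p>p_c$ we determine the $p$th moment up to a factor $1+o(1)$. The proof rests on a spectral gap for a transfer operator acting on the profile of the solution. Finally, we locate the intermittency front up to a bounded error and characterize phase transition.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the stochastic heat equation
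\begin{equation}\label{she}
\frac{\partial u}{\partial t}=\frac12\Delta u+u\dot W,\qquad t>0,\quad x\in\RR^\ell,
\end{equation}
where $W$ is the centered Gaussian noise with covariance
\[
\EE[W(\phi)W(\phi')]=\frac1{(2\pi)^\ell}\int_0^\infty\!\!\int_{\RR^\ell}\mathcal F\phi(t,\xi)\overline{\mathcal F\phi'(t,\xi)}\,\mu(d\xi)\,dt .
\]
Here $\mu$ is a nonzero symmetric tempered positive measure. The covariance $\gamma=\mathcal F^{-1}\mu$ need not be a function, and no sign is imposed on it. We write $g_t$ for the heat kernel, $P_t$ for the heat semigroup, and
\[
\gamma_\ep(x)=\frac1{(2\pi)^\ell}\int_{\RR^\ell}e^{-\ep|\xi|^2+i\xi\cdot x}\mu(d\xi).
\]
The initial condition $u_0$ is always a nonzero positive measure with $P_tu_0(x)<\infty$ for all $t$ and $x$. For integers $n\ge2$, put
\begin{equation}\label{En}
\cE_n(\gamma)=\sup_\phi\Big\{\sum_{i<j}\big\langle\gamma(x^i-x^j),\phi^2\big\rangle-\frac12\int_{\RR^{n\ell}}|\nabla\phi|^2\Big\},
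\end{equation}
where $\phi$ runs over the real Schwartz functions with $\|\phi\|_{L^2}=1$.

Huang, L\^e and Nualart \cite{HLN} proved that the $n$th moment of $u$ grows like $\exp\{t\cE_n(\gamma)+o(t)\}$. From this they obtained the speed of the intermittency fronts introduced in \cite{CK}; see also \cite{CD}. They assume either that $\gamma\ge0$ and Dalang's condition \cite{Dal} holds (their hypothesis (H.2)), or that $\ell=1$ and $\mu$ has a suitable quasi-subadditive density (their hypothesis (H.1)).

Less is known at non-integer orders. For space-time white noise, Das and Tsai \cite{DT} used exact solvability to obtain the exponent $p(p^2-1)/24$ for all $p>0$, and Ghosal and Lin \cite{GL} extended this to general data. Recently Baudoin, Chen, Chen and Kj{\ae}rsgaard \cite{BCCK}, adapting \cite{BCL}, proved that the exponents exist for real $p\ge1$. Their result covers white and Riesz noises and bounded data on a large class of metric measure spaces. We know of no result on the regularity of the exponent in $p$, or on the prefactor of a non-integer moment, for a correlated noise on $\RR^\ell$.

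We use the following two conditions.
\begin{enumerate}[leftmargin=1.2cm]
\item[(S)] $\displaystyle\iint\frac{\mu(d\xi)\,\mu(d\eta)}{(1+|\xi|^2)(1+|\xi+\eta|^2)}<\infty$.
\smallskip
\item[(M)] $\gamma_1(x)\to0$ as $|x|\to\infty$.
\end{enumerate}
Condition (M) is a mixing condition. It holds whenever $\mu$ is absolutely continuous, in particular under (H.1) and for white, Riesz and fractional noises. Condition (S) is the weakest possible hypothesis.

\begin{theorem}\label{thm:exist}
Equation \eqref{she} with $u_0=1$ has a mild solution if and only if \emph{(S)} holds. Under \emph{(S)} there is a unique mild solution for every $u_0$. It is strictly positive and has finite moments of all real orders.
\end{theorem}

In particular, (H.1) and (H.2) each imply (S). Necessary and sufficient conditions were known for nonnegative $\gamma$ \cite{Dal} and for fractional noises \cite{CH,LHW}.

For a random variable $X>0$, write $\|X\|_p=(\EE X^p)^{1/p}$ if $p\ne0$, and $\|X\|_0=\exp\EE\log X$. Let $Q_z=z+[0,1)^\ell$, $z\in\ZZ^\ell$, denote the unit cells.

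\begin{theorem}\label{thm:lyap}
Assume \emph{(S)}. There is a convex nondecreasing function $m:\RR\to\RR$ such that $\Lambda(p):=pm(p)$ satisfies $\Lambda(n)=\cE_n(\gamma)$ for all integers $n\ge2$, and the following statements hold.
\begin{enumerate}[(i)]
\item If $u_0=1$ or $u_0=\delta_0$, then for every $p\in\RR$, uniformly in $x$,
\[
\lim_{t\to\infty}\frac1t\log\Big\|\frac{u(t,x)}{P_tu_0(x)}\Big\|_p=m(p).
\]
\item Let $p_1,\dots,p_n>0$, $p=\sum p_j\ge1$ and $R>0$. Let $u_0^z$ be the restriction of $u_0$ to the ball $B(z,R)$. There are constants $c,C>0$, independent of $u_0$, such that for $t\ge3$,
\[
c\,e^{t\Lambda(p)}\sum_{z\in\ZZ^\ell}\prod_{j=1}^nP_tu_0^z(x^j)^{p_j}\le\EE\prod_{j=1}^nu(t,x^j)^{p_j}\le Ct^{\ell p/2}e^{t\Lambda(p)}\prod_{j=1}^nP_tu_0(x^j)^{p_j}.
\]
The upper bound holds for all $x^1,\dots,x^n$, and the lower bound holds when $\max|x^i-x^j|\le R$.
\item Suppose that $u_0(Q_z)\le Ce^{|z|^a}$ for some $a<2$. Then for all $p>0$ and $A>0$, uniformly in $|x|\le t^A$,
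\[
\log\EE u(t,x)^p=p\log P_tu_0(x)+t\Lambda(p)+O(\log t).
\]
\end{enumerate}
\end{theorem}

The case $p_1=\dots=p_n=1$ of (ii) contains Theorems 1.1 and 1.2 of \cite{HLN}. The next theorem is our main result.

\begin{theorem}\label{thm:main}
Assume \emph{(S)} and \emph{(M)}. There is $p_c\in[0,\infty)$ such that $m$ is constant on $(-\infty,p_c]$, and is strictly increasing and real analytic on $(p_c,\infty)$. For every real $p>p_c$ there is $\delta>0$ for which the following statements hold as $t\to\infty$, uniformly in $x\in\RR^\ell$.
\begin{enumerate}[(i)]
\item If $u_0=1$, then for some constant $C_p\in(0,\infty)$,
\[
\EE u(t,x)^p=C_p\,e^{t\Lambda(p)}\big(1+O(e^{-\delta t})\big).
\]
\item If $u_0$ has compact support, there is $H:\RR^\ell\to(0,\infty)$, with $\log H$ Lipschitz, such that
\[
\EE u(t,x)^p=H(x/t)\,e^{t\Lambda(p)}g_{t/p}(x)\big(1+O(t^{-1/2})\big).
\]
If $u_0=\delta_0$, then $H$ is constant and the error is $O(e^{-\delta t})$.
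\end{enumerate}
\end{theorem}

Thus $\Lambda$ has exactly one point of non-analyticity. By Proposition \ref{prop:phase} below, $p_c\le1$ when $\ell\le2$, and for Riesz kernels in any dimension. In these cases the numbers $\cE_n(\gamma)$ are the values at the integers of a function that is analytic on $(1,\infty)$. Some mixing is necessary: if $\gamma\equiv1$, then $m(p)=(p-1)/2$, and the power of $t$ in (ii) is wrong.

Since $\Lambda$ is strictly convex on $(p_c,\infty)$, the G\"artner--Ellis theorem gives the upper tail. For $u_0=1$, $p>p_c$ and $r=\Lambda'(p)$,
\[
\frac1t\log\PP\big(u(t,x)\ge e^{rt}\big)\to\Lambda(p)-pr .
\]

We next consider the propagation of high peaks. The growth index $\lambda_*(p)$ of \cite{CK} is the supremum of those $\alpha>0$ for which $\liminf_t t^{-1}\log\sup_{|x|\ge\alpha t}\EE u(t,x)^p>0$, with $\sup\emptyset=0$. The index $\lambda^*(p)$ is the infimum of those $\alpha>0$ for which the corresponding $\limsup$ is negative.

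\begin{corollary}\label{cor:speed}
Assume \emph{(S)} and let $p>1$ be real. Suppose that $u_0(y)\asymp e^{-\beta|y|}$ with $\beta>0$, or that $u_0$ has compact support, in which case we put $\beta=\infty$. Then
\[
\lambda_*(p)=\lambda^*(p)=\inf_{0<b<\beta}\Big(\frac b2+\frac{\Lambda(p)}{pb}\Big).
\]
If in addition \emph{(M)} holds, $u_0$ has compact support and $\Lambda(p)>0$, then with $v=\sqrt{2\Lambda(p)/p}$,
\begin{equation}\label{front}
\sup\{|x|:\EE u(t,x)^p\ge1\}=vt-\frac{\ell}{2pv}\log t+O(1).
\end{equation}
\end{corollary}

Let $\Lambda_\lambda$ be the exponent for the noise $\sqrt\lambda\,W$. We say that \emph{phase transition} occurs at order $p>1$ if $\Lambda_\lambda(p)=0$ for some $\lambda>0$.

\begin{proposition}\label{prop:phase}
Assume \emph{(S)} and let $p>1$. Phase transition occurs at order $p$ if and only if there is a constant $C$ such that, for all real Schwartz functions $\phi$,
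\begin{equation}\label{hardy}
\langle\gamma,\phi^2\rangle\le C\int_{\RR^\ell}|\nabla\phi|^2 .
\end{equation}
This never happens when $\ell\le2$.
\end{proposition}

This corrects two criteria stated in \cite{HLN}; see Remark \ref{rem:phase}.

Some questions remain open. For non-integer $p>p_c$ we identify $e^{\Lambda(p)}$ as the principal eigenvalue of an explicit operator, but we have no finite-dimensional formula like \eqref{En}. We do not compute $p_c$ in general, and we do not determine the prefactors for $p\le p_c$.

The proof of Theorem \ref{thm:main} follows the spectral approach to products of random matrices; see \cite{GLP}. The normalized solution was used as a Markov process on the torus in \cite{GK}. On $\RR^\ell$ there is neither compactness nor a uniform contraction, and we recover both from the strict inequality $m(p/2)<m(p)$. Two distant peaks are nearly independent, so they contribute at the rate $2\Lambda(p/2)<\Lambda(p)$. Hence the profiles that carry the $p$th moment have a single peak, and any two of them merge.

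Section \ref{sec:prelim} collects the tools, and Section \ref{sec:exist} proves Theorem \ref{thm:exist}. Section \ref{sec:lyap} proves Theorem \ref{thm:lyap}. Section \ref{sec:two} contains the two-particle estimates, which yield Theorem \ref{thm:main} in Section \ref{sec:gap}. Sections \ref{sec:speed} and \ref{sec:phase} treat propagation and phase transition. An exponential estimate is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}
Constants $c,C,\delta>0$ may change from line to line. For a function $f$ and a set $A$ we write $f(A)=\int_Af$. We put $\psi=\one_{Q_0}$.

\subsection{Moments of real order}
The quantity $\|X\|_p$ is nondecreasing in $p\in\RR$. Its conditional version satisfies $\|X\|_p=\big\|\|X\|_{p|\cG}\big\|_p$. For positive random variables, Minkowski's inequality holds when $p\ge1$ and is reversed when $p\le1$. Moreover,
\begin{equation}\label{subadd}
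\Big\|\sum_iX_i\Big\|_p^\sigma\le\Big\|\sum_iX_i^\sigma\Big\|_{p/\sigma}\le\sum_i\|X_i\|_p^\sigma\qquad\text{if }0<\sigma\le\min(1,p).
\end{equation}
We will use a theorem of W.-K. Chen.

\begin{theorem}[{\cite[Theorem 1]{WKC}}]\label{thm:convex}
Let $G$ be a standard Gaussian vector in $\RR^n$. Let $F$ be convex, with $\EE e^{pF(G)}<\infty$ for all $p>0$. Then $p\mapsto\log\|e^{F(G)}\|_p$ is convex on $\RR$.
\end{theorem}

\subsection{Spatial mixing}
Let $\mathfrak H$ be the Hilbert space of the noise, and let $\tau_z$ denote the spatial shift. Under (M), any square integrable functionals $U,U'$ of $W$ satisfy
\begin{equation}\label{mix}
\EE[U\cdot\tau_zU']\to\EE U\,\EE U'\qquad\text{as }|z|\to\infty .
\end{equation}
Indeed, the functions $\one_{[r,t]}\otimes g_1(\cdot-x)$ are total in $\mathfrak H$, and their inner products are multiples of $\gamma_1(x-y)$. So $\langle\phi,\tau_z\phi'\rangle_{\mathfrak H}\to0$ for all $\phi,\phi'\in\mathfrak H$. This gives \eqref{mix} for the variables $e^{W(\phi)}$, which are total in $L^2$.

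\section{Existence and uniqueness of a solution}\label{sec:exist}
Mild solutions are understood as in \cite[Definition 3.1]{HLN}. We use the standard fact that a mild solution has the Wiener chaos expansion with kernels
\begin{equation}\label{kernels}
g_{t-t_n}(x-x_n)\cdots g_{t_2-t_1}(x_2-x_1)P_{t_1}u_0(x_1),\qquad 0<t_1<\dots<t_n<t .
\end{equation}
It exists, and is then unique, exactly when this series converges in $L^2(\Omega)$ for all $(t,x)$. See \cite{HHNT} and the proof of \cite[Theorem 3.2]{HLN}.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
For $u_0=1$, the variance of the second chaos is
\begin{equation}\label{V}
V(t)=\frac1{(2\pi)^{2\ell}}\int_{a,b>0,\ a+b<t}\iint e^{-a|\xi|^2-b|\xi+\eta|^2}\mu(d\xi)\mu(d\eta)\,da\,db .
\end{equation}
The triangle of integration lies between $[0,t/2]^2$ and $[0,t]^2$. Hence $V(t)<\infty$ if and only if (S) holds, which proves necessity.

Assume (S). The noise $W_\ep=W*g_\ep$ has covariance $\gamma_\ep$. Put
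\[
\bar Z^\ep_{r,t}(x,y)=\EE_{\tilde B}\exp\Big\{\int_r^tW_\ep(ds,\tilde B_s)-\frac{t-r}2\gamma_\ep(0)\Big\},
\]
where $\tilde B$ is a Brownian bridge from $(r,x)$ to $(t,y)$. The law of this variable depends only on $t-r$, because the law of $W_\ep$ is invariant under the shears $(s,x)\mapsto(s,x+a+sv)$.

We apply H\"older's inequality first over pairs of bridges and then over the two halves of $[0,t]$. On $[0,t/2]$, the bridge from $0$ to $0$ has density at most $2^{\ell/2}$ with respect to a Brownian motion $B$. For integers $n\ge2$ this gives
\begin{equation}\label{intmom}
\EE\bar Z^\ep_{0,t}(0,0)^n=\EE\exp\Big\{\sum_{i<j}\int_0^t\gamma_\ep(\tilde B^i-\tilde B^j)\Big\}\le2^{\ell/2}\,\EE\exp\Big\{n(n-1)\int_0^{t/2}\gamma_\ep(\sqrt2B)\Big\}.
\end{equation}
By Lemma \ref{lem:JN}, this is bounded uniformly in $\ep$ and locally uniformly in $t$.

The $n$th chaos kernel of $\bar Z_{r,t}^\ep(x,y)$ has spatial Fourier transform
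\[
\frac1{n!}\prod_je^{-\ep|\xi_j|^2/2}\;\EE e^{-i\sum_j\xi_j\cdot\tilde B_{t_j}}.
\]
It is continuous in $(x,y)$. Its modulus does not depend on $(x,y)$ and increases as $\ep\downarrow0$. By monotone and dominated convergence, $\bar Z_{r,t}^\ep(x,y)$ converges in $L^2$, uniformly in $(x,y)$, to an $L^2$-continuous field $\bar Z_{r,t}(x,y)$. By \eqref{intmom}, both the convergence and the continuity hold in every $L^n$. We take a measurable version and set
\[
Z_{r,t}(x,y)=g_{t-r}(x-y)\bar Z_{r,t}(x,y),\qquad Z_{r,t}f(y)=\int f(dx)Z_{r,t}(x,y),\qquad Z_t=Z_{0,t}.
\]
Then $u(t,x)=Z_tu_0(x)$ is square integrable and has the kernels \eqref{kernels}. It is therefore the unique solution. The remaining assertions follow from Lemma \ref{lem:mom}.
\end{proof}

From now on we assume (S). The following properties pass from $Z^\ep$ to $Z$.
\begin{enumerate}[leftmargin=1.2cm]
\item[(Z1)] $Z_{r,t}$ depends only on the noise in $[r,t]$, and $Z_{r,t}(x,y)=\int Z_{r,s}(x,w)Z_{s,t}(w,y)\,dw$ almost surely for $r<s<t$.
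\item[(Z2)] For all $a,a'\in\RR^\ell$, the fields $\bar Z_{r,t}(x+a,y+a')$, $\bar Z_{0,t-r}(x,y)$ and $\bar Z_{0,t-r}(y,x)$, indexed by $(x,y)$, have the same law.
\end{enumerate}
For a probability measure $\nu$ on $\RR^{2\ell}$, define
\[
X_t(\nu)=\int\bar Z_{0,t}\,d\nu,\qquad Y_t=\bar Z_{0,t}(0,0),\qquad S_t=\int Z_t(0,y)\,dy .
\]
The ratio $u(t,x)/P_tu_0(x)$ is of the form $X_t(\nu)$. It has the law of $S_t$ if $u_0=1$, and the law of $Y_t$ if $u_0=\delta_0$.

\begin{lemma}\label{lem:mom}
The variable $X_t(\nu)$ is strictly positive, and $p\mapsto\log\|X_t(\nu)\|_p$ is convex on $\RR$. For $p\in\RR$ and $T>0$, there is $C$ such that $C^{-1}\le\|X_t(\nu)\|_p\le C$ for all $\nu$ and all $t\le T$. The same $C$ serves for all the noises $W_\ep$. Finally,
\begin{equation}\label{mink}
\|X_t(\nu)\|_p\le\|Y_t\|_p\ \text{ if }p\ge1,\qquad\|X_t(\nu)\|_p\ge\|Y_t\|_p\ \text{ if }p\le1 .
\end{equation}
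\end{lemma}
\begin{proof}
Let $(e_i)$ be an orthonormal basis of $\mathfrak H$. Let $X'$ be the conditional expectation of $\int\bar Z^\ep_{0,t}\,d\nu$ given $W(e_1),\dots,W(e_n)$. It is a mixture of exponentials of affine functions with bounded slopes, so $\log X'$ is a convex Lipschitz function of these Gaussian variables. By \eqref{intmom}, the positive moments of $X'$ are bounded uniformly in $n$, $\ep$ and $\nu$. Since $\|X'\|_1=1$, Theorem \ref{thm:convex} gives $\|X'\|_p\ge\|X'\|_2^{p-1}$ for $p<1$. Thus all real moments are uniformly bounded, and we may let $n\to\infty$ and then $\ep\downarrow0$. The inequalities \eqref{mink} follow from (Z2) and the direct and reversed Minkowski inequalities.
\end{proof}

The next consequence will be used often. Let $t-r\le2$, and let $\cG$ be a $\sigma$-field independent of the noise in $[r,t]$. For every $\cG$-measurable positive measure $\pi$ on $\RR^{2\ell}$ and every $p\in\RR$,
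\begin{equation}\label{off}
C^{-1}\int g_{t-r}(x-y)\,\pi(dx,dy)\le\Big\|\int Z_{r,t}\,d\pi\Big\|_{p|\cG}\le C\int g_{t-r}(x-y)\,\pi(dx,dy).
\end{equation}
We call an application of \eqref{off} \emph{switching off} the interval $[r,t]$. For $p\ge1$, comparisons of this kind appear in \cite{BCL,BCCK}.

\section{Lyapunov exponents -- Proof of Theorem \ref{thm:lyap}}\label{sec:lyap}

\begin{lemma}\label{lem:m}
For every $p\in\RR$, the quantities $t^{-1}\log\|S_t\|_p$ and $t^{-1}\log\|Y_t\|_p$ converge to the same finite limit $m(p)$. If $p\ge1$, then $e^{tm(p)}\le\|S_t\|_p\le\|Y_t\|_p$ for all $t$. These inequalities are reversed if $p\le1$.
\end{lemma}
\begin{proof}
Let $p\le1$; the other case is obtained by reversing the inequalities. Fix $T>0$. For $t>T$, (Z1) gives
\[
Y_t=\int\bar Z_{0,T}(0,y)\,\bar Z_{T,t}(y,0)\,g_{T(1-T/t)}(y)\,dy .
\]
Conditioning on the noise in $[0,T]$ and using \eqref{mink}, we obtain
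\[
\|Y_t\|_p\ge\|X_T(\delta_0\otimes g_{T(1-T/t)})\|_p\,\|Y_{t-T}\|_p .
\]
The first factor tends to $\|S_T\|_p$ as $t\to\infty$, by $L^2$ convergence and Lemma \ref{lem:mom}. Iteration yields
\[
\liminf_{t\to\infty}\frac1t\log\|Y_t\|_p\ge\frac1T\log\|S_T\|_p\ge\frac1T\log\|Y_T\|_p .
\]
Let $T\to\infty$. The limit is finite because $\|Y_t\|_p\le1$.
\end{proof}

By Lemma \ref{lem:mom}, $m$ is convex and nondecreasing. Part (i) of Theorem \ref{thm:lyap} follows.

\begin{lemma}\label{lem:cell}
Let $p\in\RR$, $R>0$ and $t\ge3$. If $\nu$ is supported in a product of two balls of radius $R$, then
\[
c\|Y_{t-1}\|_p\le\|X_t(\nu)\|_p\le C\|Y_{t+2}\|_p .
\]
If $\nu_1,\dots,\nu_n$ are supported in the same such product, $p_j>0$ and $p=\sum p_j$, then $\EE\prod_jX_t(\nu_j)^{p_j}\ge c\|Y_{t-1}\|_p^p$.
\end{lemma}
\begin{proof}
By (Z2), we may center both balls at $0$. Put
\[
U_\alpha=t^{\ell/2}\iint g_\alpha(x)Z_{1,t-1}(x,y)g_\alpha(y)\,dx\,dy,
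\]
and let $\cG$ be generated by the noise in $[1,t-1]$. For $|x|,|y|\le R$ we have $g_t(x-y)\asymp t^{-\ell/2}$ and $cg_{1/2}\le g_1(\cdot-x)\le Cg_2$. Switching off $[0,1]$ and $[t-1,t]$ therefore gives
\[
cU_{1/2}\le\|X_t(\nu)\|_{p|\cG}\le CU_2 .
\]
Switching off two intervals of length $\alpha\le2$ gives $\|U_\alpha\|_p\asymp\|Y_{t-2+2\alpha}\|_p$. This proves the first claim. For the second, Jensen's inequality gives
\[
\EE\Big[\prod_jX_t(\nu_j)^{p_j}\Big|\,\cG\Big]\ge\prod_j\|X_t(\nu_j)\|_{0|\cG}^{p_j}\ge cU_{1/2}^p .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:D}
For $p>0$ and $t\ge1$, we have $D(t):=\|\sup_z(Z_t\psi)(Q_z)\|_p\le Ce^{tm(p)}$.
\end{lemma}
\begin{proof}
Let $z$ maximize $(Z_t\psi)(Q_z)$, and let $z'$ maximize $(Z_{t+1,t+1+r}\one_{Q_z})(Q_{z'})$. Neither depends on the noise in $[t,t+1]$. In $(Z_{t+1+r}\psi)(Q_{z'})$, restrict the positions at times $t$ and $t+1$ to $Q_z$, and switch off $[t,t+1]$. This gives $D(t+1+r)\ge cD(t)D(r)$, so $cD(t-1)$ is supermultiplicative.

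Since $P_1\psi\le Cg_2$, switching off also gives $D(t)\le C\|S_{t+1}\|_p$. The exponential rate of $D$ is therefore at most $m(p)$, and supermultiplicativity yields $cD(t-1)\le e^{tm(p)}$.
\end{proof}

As in the fractional moment method \cite{CV}, we measure functions cell by cell. For $0<\sigma\le\min(1,p)$, put
\[
N(f)=\sum_{z\in\ZZ^\ell}|f|(Q_z)^\sigma,\qquad a_p(t)=\sup\big\{\|N(Z_tf)\|_{p/\sigma}:\ f\in L^1,\ f\ge0,\ N(f)=1\big\}.
\]
The functional $N$ is subadditive and homogeneous of degree $\sigma$, and $N(f)\ge\|f\|_{L^1}^\sigma$. By Minkowski's inequality, the supremum may be restricted to probability densities on $Q_0$. By (Z1), $a_p$ is submultiplicative.

\begin{lemma}\label{lem:poly}
Let $p>0$. For all $t>0$,
\begin{equation}\label{apoly}
e^{\sigma tm(p)}\le a_p(t)\le C(1+t)^Ce^{\sigma tm(p)}.
\end{equation}
For all $t\ge2$,
\begin{equation}\label{Ypoly}
ct^{-C}e^{tm(p)}\le\|Y_t\|_p\le Ct^{\ell/2}e^{tm(p)} .
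\end{equation}
\end{lemma}
\begin{proof}
For bounded $t$, the upper bound in \eqref{apoly} and both bounds in \eqref{Ypoly} follow from Lemma \ref{lem:mom} and \eqref{subadd}. Let $t\ge3$, and let $f$ be a probability density on $Q_0$. Then $(Z_tf)(Q_z)=(P_tf)(Q_z)X_t(\nu)$, with $\nu$ supported in $Q_0\times Q_z$. By Lemma \ref{lem:cell},
\[
ct^{-\ell/2}\|Y_{t-1}\|_p\le\|(Z_t\psi)(Q_0)\|_p\le\min\big(D(t),a_p(t)^{1/\sigma}\big).
\]
This gives the upper bound in \eqref{Ypoly}. With submultiplicativity, it also gives the lower bound in \eqref{apoly}. Next, \eqref{subadd} and Lemma \ref{lem:cell} yield
\[
a_p(t)\le C\|Y_{t+2}\|_p^\sigma\,\sup_fN(P_tf)\le Ct^{\ell/2}\|Y_{t+2}\|_p^\sigma,
\]
which implies the two remaining bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lyap}]
\emph{Part (ii).} The upper bound follows from H\"older's inequality, \eqref{mink} and \eqref{Ypoly}. For the lower bound, let $u^z$ be the solution started from $u_0^z$, so that $u\ge c\sum_zu^z$. By H\"older's inequality and the assumption $p\ge1$,
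\[
\prod_j\Big(\sum_zu^z(t,x^j)\Big)^{p_j}\ge\Big(\sum_z\prod_ju^z(t,x^j)^{p_j/p}\Big)^p\ge\sum_z\prod_ju^z(t,x^j)^{p_j}.
\]
Apply Lemma \ref{lem:cell} to each term, and use $\|Y_{t-1}\|_p\ge e^{(t-1)m(p)}$.

\emph{Part (iii).} Write
\[
\frac{u(t,x)}{P_tu_0(x)}=\sum_zw_zX_t(\nu_z),\qquad w_z=\frac{P_t(\one_{Q_z}u_0)(x)}{P_tu_0(x)},
\]
where $\nu_z$ is supported in $Q_z\times\{x\}$. By Lemma \ref{lem:cell} and \eqref{Ypoly}, $\|X_t(\nu_z)\|_p=t^{O(1)}e^{tm(p)}$ uniformly in $z$. For $|x|\le t^A$ we have $P_tu_0(x)\ge\exp(-Ct^{2A})$. Since $a<2$, there is $A'$ such that $w_z\le e^{-|z|}$ for $|z|\ge t^{A'}$ and large $t$. Therefore $\max_zw_z\ge t^{-C}$ and $\sum_zw_z^\sigma\le t^C$. Keeping the largest term gives the lower bound, and \eqref{subadd} gives the upper bound.

\emph{Integer orders.} Let $m_\ep$, $S^\ep_t$ and $Y^\ep_t$ be the objects associated with $W_\ep$. Since $\gamma_\ep$ is bounded and continuous, the classical Feynman--Kac asymptotics \cite[Theorem 4.1.6]{Cbook} give
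\[
nm_\ep(n)=\lim_{t\to\infty}\frac1t\log\EE\exp\Big\{\sum_{i<j}\int_0^t\gamma_\ep(B^i-B^j)\Big\}=\cE_n(\gamma_\ep).
\]
The constants in the upper bound \eqref{Ypoly} come only from Lemma \ref{lem:mom}, so they do not depend on $\ep$. Thus
\[
e^{tm_\ep(n)}\le\|Y_t^\ep\|_n\le Ct^{\ell/2}e^{tm_\ep(n)}.
\]
Letting $\ep\downarrow0$ and then $t\to\infty$ shows that $m_\ep(n)\to m(n)$.

It remains to see that $\cE_n(\gamma_\ep)\to\cE_n(\gamma)$. Testing with a fixed $\phi$ gives $\liminf\cE_n(\gamma_\ep)\ge\cE_n(\gamma)$. Conversely, $\gamma_\ep=\gamma*g_{2\ep}$. Hence the functional in \eqref{En} for $\gamma_\ep$ at $\phi$ is a Gaussian average of the functional for $\gamma$ at the translates of $\phi$. This gives $\cE_n(\gamma_\ep)\le\cE_n(\gamma)$.
\end{proof}

We end this section with the negative orders. The idea of using many parallel corridors is familiar from lower tail estimates for lattice polymers \cite{BA}.

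\begin{lemma}\label{lem:neg}
Under \emph{(M)}, $m(p)=m(0)$ for all $p<0$.
\end{lemma}
\begin{proof}
Fix $T\ge3$ and let $t=n(T+1)+1$. Split $[0,t]$ into $n+1$ unit intervals alternating with $n$ blocks of length $T$. For the $j$th block $[r,r+T]$, put $U_j(z)=(Z_{r,r+T}\one_{Q_z})(Q_z)$.

In $Z_t(0,0)$, switch off all the unit intervals. For each $z$, the resulting expression is at least $c_zc^n\prod_jU_j(z)$, as we see by restricting all intermediate positions to $Q_z$. Take the geometric mean of these bounds over $z$ in a finite cube $I\subset\ZZ^\ell$. By independence of the blocks,
\[
\|Z_t(0,0)\|_p\ge c_I\,c^n\Big\|\exp\Big\{\frac1{|I|}\sum_{z\in I}\log U_1(z)\Big\}\Big\|_p^n,
\]
where $c$ depends on neither $I$ nor $T$.

As $I\uparrow\ZZ^\ell$, the average in the exponent tends to $\EE\log U_1(0)$ in $L^2$, by \eqref{mix}. By Jensen's inequality, the moment of order $2p$ of the exponential is at most $\EE U_1(0)^{2p}$. So the norm converges to $\|U_1(0)\|_0$, which is at least $cT^{-\ell/2}\|Y_T\|_0$ by \eqref{mink}. Letting $n\to\infty$ and then $I\uparrow\ZZ^\ell$, we get
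\[
(T+1)m(p)\ge\log\|Y_T\|_0-C\log T.
\]
Divide by $T$ and let $T\to\infty$.
\end{proof}

Define $p_c=\sup\{p:m(p)=m(0)\}$. Testing \eqref{En} with a product of Gaussians gives $\cE_n(\gamma)\ge cn(n-1)-Cn$. Hence $m(n)>0=m(1)\ge m(0)$ for large $n$, and $p_c<\infty$. By convexity, $m$ is strictly increasing on $[p_c,\infty)$, and
\begin{equation}\label{strict}
m(p/2)<m(p)\qquad\text{for all }p>p_c .
\end{equation}

\section{Estimates for two particles}\label{sec:two}
In this section and the next, we assume (M) and fix $p>p_c$ and $0<\sigma<\min(1,p/2)$. We write
\[
k=p/\sigma>2,\qquad\theta=\sigma m(p),\qquad\theta'=\sigma m(p/2),\qquad\Lambda=\Lambda(p)=k\theta,\qquad a(t)=a_p(t).
\]
By \eqref{strict}, $\theta'<\theta$.

We define $N$ on $L^1(\RR^{2\ell})$ using the cells $Q_z\times Q_{z'}$, so that $N(f\otimes f')=N(f)N(f')$. For a nonnegative random kernel $G$ on $\RR^{2\ell}$, put
\[
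\tn G=\sup\{\|N(Gw)\|_{k/2}:\ w\ge0,\ N(w)=1\}.
\]
Again it suffices to consider probability densities $w$ on a single cell. The quantity $\tn\cdot$ is subadditive, and it is submultiplicative for independent kernels. The two-particle kernel is
\[
K_t(x,y;x',y')=Z_t(x,x')Z_t(y,y').
\]

\begin{lemma}\label{lem:far}
\begin{enumerate}[(i)]
\item For all $t>0$, $\tn{K_t}\le C(1+t)^Ce^{2\theta t}$.
\item Fix $t\ge2$. Let $\chi_j:\RR^{4\ell}\to[0,1]$ be measurable random functions with $\EE\chi_j\to0$ locally uniformly. Suppose that the law of $\chi_jK_t$ is invariant under shifting all four variables by an element of $\ZZ^\ell$. Then, for $j$ large,
\[
\tn{\chi_jK_t}\le b(t):=Ct^Ce^{2\theta't},
\]
where $C$ depends on neither $t$ nor $(\chi_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w$ be a probability density on $Q_z\times Q_{z'}$, let $A,A'$ be cells, and put $q=\max(1,p/2)$. For a random function $\chi$ with $0\le\chi\le1$, Minkowski's and H\"older's inequalities give
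\begin{equation}\label{crude}
\|(\chi K_tw)(A\times A')\|_{q}\le\|Y_t\|_{4q}^2\int w(x,y)\int_{A\times A'}g_t(x-x')g_t(y-y')\,(\EE\chi)^{1/(2q)} .
\end{equation}
Taking $\chi=1$ and using \eqref{subadd} proves (i) for $t\le2$.

Let $t\ge2$, and let $\cG$ be generated by the noise after time $1$. Put $\phi_z=Z_{1,t}g_2(\cdot-z)$ and $U(z)=N(\phi_z)$. For $x\in Q_z$, switching off $[0,1]$ gives $\|\int_AZ_t(x,x')dx'\|_{2q|\cG}\le C\phi_z(A)$. Hence
\[
\|(K_tw)(A\times A')\|_{q|\cG}\le C\phi_z(A)\phi_{z'}(A').
\]
Summing over cells with the conditional form of \eqref{subadd}, we obtain
\begin{equation}\label{UU}
\|N(K_tw)\|_{k/2}\le C\|U(z)U(z')\|_{k/2}.
\end{equation}
The right side is at most $C\|U(0)\|_k^2\le Ca(t-1)^2$, so (i) follows from \eqref{apoly}.

By \eqref{mix}, as $|z-z'|\to\infty$,
\[
\|U(z)U(z')\|_{k/2}\to\|U(0)\|_{k/2}^2\le Ca_{p/2}(t-1)^2 .
\]
So there is $R=R(t)$ such that the left side of \eqref{UU} is at most $b(t)$ when $|z-z'|>R$. When $|z-z'|\le R$, we may take $z=0$. Then \eqref{crude} with $\chi=\chi_j$ tends to $0$ for each $(A,A')$, uniformly in $w$, and has Gaussian decay in $(A,A')$, uniformly in $j$. By \eqref{subadd} and dominated convergence, $\|N(\chi_jK_tw)\|_{k/2}\to0$ uniformly over such $w$.
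\end{proof}

\begin{lemma}\label{lem:anti}
There is $\delta>0$ such that, for all $t>0$ and all $w$ with $w(x,y)=-w(y,x)$,
\[
\|N(K_tw)\|_{k/2}\le Ce^{(2\theta-\delta)t}N(w).
\]
\end{lemma}
\begin{proof}
Fix $T\ge2$. Write $K=K_T$, $K^*(x,y;x',y')=K(y,x;x',y')$ and
\[
\kappa=\frac{|K-K^*|}{K+K^*}\in[0,1).
\]
If $w$ is antisymmetric, then so is $Kw$, and $Kw=\frac12(K-K^*)w$. Since $\kappa$ and $|w|$ are symmetric in $(x,y)$,
\begin{equation}\label{kappa}
|Kw|\le\tfrac12\big(\kappa(K+K^*)\big)|w|=(\kappa K)|w| .
\end{equation}

Let $\chi_j=\one\{\kappa>1-1/j\}$. Because $1-\kappa\ge\min(K/K^*,K^*/K)$,
\[
\EE\chi_j\le j^{-1}\EE(K/K^*+K^*/K).
\]
This tends to $0$ locally uniformly, by Lemma \ref{lem:mom}. Fix $j$ with $\tn{\chi_jK}\le b(T)$. Then $\kappa K\le G^0+G^1$, where
\[
G^0=(1-1/j)(1-\chi_j)K,\qquad G^1=\chi_jK .
\]

Iterate \eqref{kappa} over $n$ consecutive blocks of length $T$, and expand the result into $2^n$ products of independent kernels. The products with at least $n/2$ factors of type $G^0$ add up to a kernel bounded by $(1-1/j)^{n/2}K_{nT}$. Each of the other products has more than $n/2$ factors of type $G^1$. So its norm is at most $(\bar b\,b(T))^{n/2}$, where $\bar b=\max(\tn K,b(T))\le CT^Ce^{2\theta T}$. For $N(w)=1$, we conclude that
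\[
\|N(K_{nT}w)\|_{k/2}\le(1-1/j)^{\sigma n/2}\,C(nT)^Ce^{2\theta nT}+\big(CT^Ce^{(\theta+\theta')T}\big)^n .
\]
Choose $T$ so large that $CT^Ce^{(\theta+\theta')T}<e^{2\theta T}$. This proves the claim for $t=nT$. Intermediate times follow from Lemma \ref{lem:far}(i).
\end{proof}

We now pass to normalized profiles. Let
\[
\Sigma=\{f\in L^1:f\ge0,\ N(f)=1\},\qquad\hat f=N(f)^{-1/\sigma}f .
\]
For $f\in\Sigma$, put $M_t=N(Z_tf)$ and $f_t=\widehat{Z_tf}$; for $f'\in\Sigma$, define $M'_t$ and $f'_t$ likewise. We compare profiles by means of
\[
d(f,f')=N(f\otimes f'-f'\otimes f).
\]
Clearly $d\le2$ and $d(f,f')\le2N(f-f')$ on $\Sigma$. Conversely, integrating the second variable over each cell gives
\[
d(f,f')\ge\sum_{z:\,f'(Q_z)>0}f'(Q_z)^\sigma N\Big(f-\frac{f(Q_z)}{f'(Q_z)}f'\Big).
\]
The weights $f'(Q_z)^\sigma$ sum to one. So there is $\alpha\ge0$ such that
\begin{equation}\label{proj}
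N(f-\alpha f')\le d(f,f'),\qquad\text{and hence}\qquad|1-\alpha^\sigma|\le d(f,f').
\end{equation}
Moreover, $M_tM'_t\,d(f_t,f'_t)=N\big(K_t(f\otimes f'-f'\otimes f)\big)$. By H\"older's inequality, Lemma \ref{lem:anti} and \eqref{apoly}, after decreasing $\delta$,
\begin{equation}\label{sync}
\EE\big[(M_tM'_t)^{k/2}d(f_t,f'_t)\big]\le a(t)^{k-2}\,Ce^{(2\theta-\delta)t}d(f,f')\le Ce^{(\Lambda-\delta)t}d(f,f').
\end{equation}

For $\eta>0$, let $\cL_\eta=\{f\in\Sigma:\sup_zf(Q_z)\ge\eta\}$.

\begin{lemma}\label{lem:loc}
There are $C,\delta>0$ with the following property. For each $t\ge2$ there exist $\eta>0$ and a finite set $\Sigma_t\subset\Sigma$ such that, for all $f\in\Sigma$,
\begin{align}
\EE\big[M_t^k;\ f_t\notin\cL_\eta\big]&\le Ce^{(\Lambda-\delta)t},\label{loc1}\\
\EE\Big[M_t^k\min_{\phi\in\Sigma_t}\inf_{z\in\ZZ^\ell}d(f_t,\tau_z\phi)\Big]&\le Ce^{(\Lambda-\delta)t}.\label{loc2}
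\end{align}
\end{lemma}
\begin{proof}
Let $\chi_L$ be the indicator that $x'\in Q_z$ and $y'\in Q_{z'}$ with $|z-z'|>L$. Choose $L$ with $\tn{\chi_LK_t}\le b(t)$. Let $B_z$ be the union of the cells $Q_{z'}$ with $|z'-z|\le L$, and let $J$ be their number. Put
\[
\rho=\frac{N(\chi_LK_t(f\otimes f))}{M_t^2}=\sum_zf_t(Q_z)^\sigma N(f_t\one_{B_z^c}).
\]
By H\"older's inequality,
\[
\EE[M_t^k\rho]\le a(t)^{k-2}b(t)\le Ce^{(\Lambda-\delta)t}.
\]
There is a random $z$ with $N(f_t\one_{B_z^c})\le\rho$. If $\rho\le1/2$, then $f_t\in\cL_\eta$ with $\eta=(2J)^{-1/\sigma}$. So \eqref{loc1} follows from Markov's inequality.

Let $A_j$ be the operator that averages over dyadic cubes of side $2^{-j}$; it preserves the mass of each cell. We claim that
\[
\ep_j:=\sup_{f\in\Sigma}\|N(Z_tf-A_jZ_tf)\|_k\to0 .
\]
It suffices to consider probability densities $f$ on $Q_0$. For these, the $L^{\max(p,1)}$ norm of $|Z_tf-A_jZ_tf|(Q_{z'})$ is at most
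\[
\sup\big\{\|Z_t(x,y)-Z_t(x,y')\|_{\max(p,1)}:\ x\in Q_0,\ y,y'\in Q_{z'},\ |y-y'|\le2^{-j}\sqrt\ell\big\}.
\]
This tends to $0$ for each $z'$ and has Gaussian decay in $z'$. The claim follows from \eqref{subadd}.

After a translation, $\one_{B_z}A_jf_t$ lies in a fixed compact subset of a finite-dimensional space. Choose a finite $\ep$-net of this set for $N$, consisting of nonzero nonnegative functions. Some translate $\phi$ of a point of the net satisfies
\[
\zeta:=N(f_t-\phi)\le\rho+N(f_t-A_jf_t)+\ep .
\]
If $\zeta\le1/2$, then $d(f_t,\hat\phi)\le2\zeta/N(\phi)\le4\zeta$. If $\zeta>1/2$, the bound $d(f_t,\hat\phi)\le4\zeta$ is trivial. Finally,
\[
\EE[M_t^k\zeta]\le\EE[M_t^k\rho]+a(t)^{k-1}\ep_j+a(t)^k\ep .
\]
Take $j$ large and $\ep$ small, and let $\Sigma_t$ be the normalized net.
\end{proof}

\section{Spectral gap -- Proof of Theorem \ref{thm:main}}\label{sec:gap}
Let $\cB$ be the Banach space of functions $F:\Sigma\to\mathbb C$ that are invariant under $\ZZ^\ell$-translations and satisfy
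\[
\|F\|_\cB=\|F\|_\infty+\Lip F<\infty,\qquad\Lip F=\sup_{f\ne f'}\frac{|F(f)-F(f')|}{d(f,f')}.
\]
By (Z1), the formula
\[
T_tF(f)=\EE\big[M_t^kF(f_t)\big]
\]
defines a positive semigroup. Put $R_t=e^{-t\Lambda}T_t$.

\begin{proposition}\label{prop:gap}
There are a strictly positive $h\in\cB$ and a positive linear functional $\pi$ on $\cB$, with $\pi(h)=1$, such that for integers $n$,
\[
\|R_nF-\pi(F)h\|_\cB\le Ce^{-\delta n}\|F\|_\cB .
\]
The same bound holds in the supremum norm for all real $t>0$. If $F\ge0$ and $\inf_{\cL_\eta}F>0$ for all small $\eta$, then $\pi(F)>0$.
\end{proposition}
\begin{proof}
\emph{Step 1: quasi-compactness.} By \eqref{proj}, $\|M_t-M'_t\|_k\le2a(t)d(f,f')$. Moreover,
\begin{equation}\label{diff}
|M_t^kF(f_t)-M_t'^kF(f'_t)|\le|M_t^k-M_t'^k|\,\|F\|_\infty+(M_tM'_t)^{k/2}d(f_t,f'_t)\Lip F .
\end{equation}
Together with \eqref{sync}, this gives the Doeblin--Fortet inequality
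\begin{equation}\label{DF}
\|T_tF\|_\cB\le Ce^{(\Lambda-\delta)t}\Lip F+Ca(t)^k\|F\|_\infty .
\end{equation}
Since $\|T_t1\|_\infty=a(t)^k$, it follows from \eqref{apoly} that $T_1$ has spectral radius $e^\Lambda$.

If $F$ vanishes on the finite set $\Sigma_t$, then $\|T_tF\|_\infty\le Ce^{(\Lambda-\delta)t}\Lip F$ by \eqref{loc2}. Applying \eqref{DF} twice gives, for such $F$,
\[
\|T_{2t}F\|_\cB\le Ct^Ce^{(2\Lambda-\delta)t}\|F\|_\cB .
\]
So for a large integer $t$, the operator $R_{2t}$ has norm at most $1/2$ on a closed subspace of finite codimension. For $|\zeta|>1/2$, the operator $\zeta-R_{2t}$ is bounded below on that subspace. It is therefore semi-Fredholm, and its index is zero by continuity. Hence the spectrum of $R_1$ near the unit circle consists of isolated eigenvalues of finite algebraic multiplicity \cite[Chapter IV, \S5]{Kato}.

\emph{Step 2: bounded powers.} Let $f$ be a probability density on $Q_0$. Switching off $[0,1]$ in each term of $N(Z_tf)$ gives $\|N(Z_tf)\|_k\le C\|N(Z_{1,t}P_1f)\|_k$. Since $P_1f\le C\sum_ze^{-c|z|^2}\one_{Q_z}$, we obtain
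\begin{equation}\label{psi}
e^{t\Lambda}\le a(t)^k\le C\,T_{t-1}1(\psi),\qquad t>1 .
\end{equation}
Let $t_0\ge2$ be an integer, and let $\eta$ be given by Lemma \ref{lem:loc} for $t=t_0$. By \eqref{loc1} and the Markov property, for $n>t_0$ and $f\in\Sigma$,
\begin{equation}\label{return}
R_n1(f)\le Ce^{-\delta t_0}R_{n-t_0}1(f)+e^{-n\Lambda}\EE[M_n^k;\ f_n\in\cL_\eta].
\end{equation}
For $f=\psi$, the last term is at most $e^{-n\Lambda}\eta^{-p}D(n)^p$, which is bounded by Lemma \ref{lem:D}. Taking $t_0$ with $Ce^{-\delta t_0}\le1/2$ shows that $\sup_nR_n1(\psi)<\infty$. By \eqref{psi} and \eqref{DF}, $C_0:=\sup_n\|R_n\|_{\cB\to\cB}<\infty$.

It follows that
\[
R_n=\sum_j\zeta_j^n\Pi_j+O(e^{-\delta n}),
\]
with finitely many $\zeta_j$ of modulus one and projections $\Pi_j$ of finite rank. Let $\Pi=\sum_j\Pi_j\ne0$, and let $E$ be its range. Choose $n_i\to\infty$ with $\zeta_j^{n_i}\to1$ for all $j$. Then $R_{n_i}\to\Pi$, so $\Pi$ is positive. Put $h=\Pi1$. Every real $F\in E$ satisfies $|F|\le\|F\|_\infty h$.

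\emph{Step 3: minorization.} We claim that for each $\eta>0$ there is $c>0$ such that, for $F\ge0$ in $\cB$ and $f\in\cL_\eta$,
\begin{equation}\label{minor}
R_{n+1}F(f)\ge cR_nF(\psi)-Ce^{-\delta n}\Lip F .
\end{equation}
We may assume that $f(Q_0)\ge\eta$, so that $P_1f\ge c\psi$. Put $\phi=Z_{1,n+1}\psi$, $M'=N(\phi)$ and $M=M_{n+1}$. Then
\[
T_{n+1}F(f)\ge\EE\big[\min(M,M')^kF(\hat\phi)\big]-\Lip F\;\EE\big[(MM')^{k/2}d(f_{n+1},\hat\phi)\big].
\]
Conditioning on $Z_1f$ and applying \eqref{sync} bounds the last expectation by $Ca(1)^{k/2}e^{(\Lambda-\delta)n}$.

For the first expectation, let $\cG$ be generated by the noise after time $1$. By \eqref{off},
\[
(Z_{n+1}f)(Q_z)\ge c\,X_z\,\phi(Q_z),\qquad\text{where }\EE[X_z^{-\sigma}|\cG]\le C .
\]
Thus $M/M'\ge c\sum_z\hat\phi(Q_z)^\sigma X_z^\sigma$. The weights $\hat\phi(Q_z)^\sigma$ are $\cG$-measurable and sum to one, so Jensen's inequality gives $\EE[M'/M|\cG]\le C$. Hence $\EE[\min(M,M')^k|\cG]\ge cM'^k$. The first expectation is therefore at least $cT_nF(\psi)$, and \eqref{minor} follows.

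\emph{Step 4: the space $E$ is one-dimensional.} Define the positive linear functional $\omega(F)=\lim_iR_{n_i-1}F(\psi)$. By \eqref{psi}, $\omega(h)=\omega(1)>0$. By \eqref{minor}, every nonnegative $F\in E$ satisfies $F\ge c_\eta\,\omega(F)$ on $\cL_\eta$. Each $f\in\Sigma$ lies in some $\cL_\eta$, so $h>0$ everywhere.

Now choose $t_0$ in \eqref{return} so that $Ce^{-\delta t_0}C_0\le1/2$. The function $\lim_iR_{n_i-t_0}1$ belongs to $E$ and is bounded by $C_0$, hence by $C_0h$. Therefore, for the corresponding $\eta$ and all smaller ones,
\begin{equation}\label{half}
\liminf_ie^{-n_i\Lambda}\EE[M_{n_i}^k;\ f_{n_i}\in\cL_\eta]\ge\tfrac12h(f).
\end{equation}
For nonnegative $F\in E$, this gives
\[
F=\lim_iR_{n_i}F\ge\tfrac12c_\eta\,\omega(F)\,h .
\]

Let $F\in E$ be real, and put $\alpha=\inf F/h$ and $\beta=\sup F/h$. Apply the last inequality to $F-\alpha h$ and to $\beta h-F$. The ratio of each of these functions to $h$ has infimum zero, so $\omega$ vanishes on both. Hence $\alpha=\beta$, and $E=\mathbb Ch$. The eigenvalue of $h$ is positive and has modulus one, so it equals $1$. This proves the first assertion, with $\Pi F=\pi(F)h$. The last assertion follows from \eqref{half}.

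For real $t$, the operator $R_t$ commutes with $\Pi$, so $R_th=r(t)h$. The function $r$ is positive, multiplicative and locally bounded, and $r(1)=1$. Hence $r\equiv1$. Writing $R_t=R_{t-\lfloor t\rfloor}R_{\lfloor t\rfloor}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:neg} and the discussion following it show that $m$ is constant on $(-\infty,p_c]$ and strictly increasing afterwards.

\emph{Analyticity.} Keep $\sigma$, and hence $\cB$, fixed. For complex $q$ near $p$, define
\[
T^{(q)}F(f)=\EE[M_1^{q/\sigma}F(f_1)].
\]
The estimate \eqref{diff} holds with $M_1^{q/\sigma}$ in the differences and with $\operatorname{Re}q/\sigma$ in place of $k$ in the last term. Together with \eqref{crude}, it shows that $\|T^{(q)}\|_{\cB\to\cB}$ is locally bounded. For each $F$ and $f$, the map $q\mapsto T^{(q)}F(f)$ is analytic. By Cauchy's formula, $q\mapsto T^{(q)}$ is then analytic in operator norm.

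By Proposition \ref{prop:gap}, $e^{\Lambda(p)}$ is an algebraically simple eigenvalue of $T^{(p)}$, and the rest of the spectrum lies in a smaller disk. Both properties persist for $q$ near $p$, and the eigenvalue depends analytically on $q$ \cite[Chapter VII, \S1]{Kato}. For real $q$ this eigenvalue is $e^{\Lambda(q)}$, by Proposition \ref{prop:gap} at order $q$. Hence $\Lambda$ and $m$ are analytic at $p$.

\emph{Two observables.} Put
\[
F_1(f)=\|f\|_{L^1}^p,\qquad F_2(f)=\EE\int Z_1f(y)^p\,dy .
\]
By \eqref{off}, $F_2(f)\asymp\int(P_1f)^p$. On nonnegative functions, each $F_i^{1/k}$ is monotone, subadditive, homogeneous of degree $\sigma$, and bounded by $CN$. By \eqref{proj}, $F_i\in\cB$. Both functions are bounded below on every nonempty $\cL_\eta$, so $\pi(F_i)>0$.

Let $\phi$ be a nonzero positive measure with compact support. As in Lemma \ref{lem:poly}, $\|N(Z_1\phi)\|_k\le CN(\phi)$. Conditioning at time $1$ and applying Proposition \ref{prop:gap} gives
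\begin{equation}\label{Fi}
\EE F_i(Z_t\phi)=e^{t\Lambda}\big(h_i(\phi)+O(e^{-\delta t})N(\phi)^k\big),
\end{equation}
where
\[
h_i(\phi)=e^{-\Lambda}\pi(F_i)\,\EE\big[N(Z_1\phi)^k\,h(\widehat{Z_1\phi})\big]>0 .
\]
Since $F_1(Z_t\delta_0)=S_t^p$, part (i) follows.

\emph{Part (ii).} Let $\phi$ be supported in $B(0,R)$, and put $\Phi_t(\phi)=\EE Z_t\phi(0)^p$. By (Z2), the fields $\bar Z_{0,t}(\cdot,x)$ and $\bar Z_{0,t}(\cdot,0)$ have the same law. Therefore
\begin{equation}\label{tilt}
\EE Z_t\phi(x)^p=e^{-p|x|^2/(2t)}\,\Phi_t\big(e^{x\cdot y/t}\phi(dy)\big).
\end{equation}
Since $\Phi_t$ is monotone and homogeneous of degree $p$, the last factor lies between $e^{-pR|x|/t}\Phi_t(\phi)$ and $e^{pR|x|/t}\Phi_t(\phi)$. Integrating in $x$ gives
\[
\EE F_2(Z_{t-1}\phi)=(2\pi t/p)^{\ell/2}\,\Phi_t(\phi)\big(1+O(Rt^{-1/2})\big).
\]
Compare this with \eqref{Fi}. By Lemma \ref{lem:cell}, $\Phi_t(\phi)\ge cN(\phi)^k\Phi_{t-1}(\delta_0)$, so $h_2(\phi)\ge cN(\phi)^k$, with $c$ depending on $R$. Hence, uniformly in $\phi$,
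\[
\Phi_t(\phi)=e^{-\Lambda}h_2(\phi)\,e^{t\Lambda}g_{t/p}(0)\big(1+O(Rt^{-1/2}+e^{-\delta t})\big).
\]
Inserting this into \eqref{tilt} proves (ii), with $H(v)=e^{-\Lambda}h_2(e^{v\cdot y}u_0(dy))$. By \eqref{Fi}, $h_2$ is monotone and homogeneous of degree $p$, so $\log H$ is $pR$-Lipschitz. For $u_0=\delta_0$ we may take $R=0$.
\end{proof}

\section{Speed of propagation of high peaks}\label{sec:speed}
\begin{proof}[Proof of Corollary \ref{cor:speed}]
Use the upper bound of Theorem \ref{thm:lyap}(ii) for all $|x|\ge\alpha t$, and Theorem \ref{thm:lyap}(iii) at a point with $|x|=\alpha t$. Laplace's method for $P_tu_0$ then gives
\[
\lim_{t\to\infty}\frac1t\log\sup_{|x|\ge\alpha t}\EE u(t,x)^p=\Lambda(p)-p\sup_{0<b<\beta}\Big(b\alpha-\frac{b^2}2\Big).
\]
The right side is strictly decreasing in $\alpha>0$, and it changes sign at the stated infimum.

If $\Lambda(p)>0$, then $m(p)>0\ge m(0)$, so $p>p_c$. Theorem \ref{thm:main}(ii) gives, uniformly in $x$,
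\[
\log\EE u(t,x)^p=t\Lambda(p)-\frac{p|x|^2}{2t}-\frac\ell2\log t+O\Big(1+\frac{|x|}t\Big).
\]
Solving for $|x|$ gives \eqref{front}.
\end{proof}

\section{Phase transition}\label{sec:phase}
\begin{proof}[Proof of Proposition \ref{prop:phase}]
Let $u_\lambda$ be the solution with noise $\sqrt\lambda\,W$ and $u_0=1$. As observed in \cite{Le} and \cite[Lemma 8.1]{HLN}, Nelson's hypercontractivity gives, for $1<p\le q$,
\[
1\le\|u_{\lambda(p-1)/(q-1)}(t,x)\|_q\le\|u_\lambda(t,x)\|_p\le\|u_\lambda(t,x)\|_q .
\]
So the occurrence of phase transition does not depend on $p>1$. For $p=2$, separating the center of mass in \eqref{En} gives
\begin{equation}\label{E2}
\Lambda_\lambda(2)=\sup_{\|\phi\|_{L^2}=1}\Big\{\lambda\langle\gamma,\phi^2\rangle-\int_{\RR^\ell}|\nabla\phi|^2\Big\}.
\end{equation}
This vanishes for some $\lambda>0$ exactly when \eqref{hardy} holds.

Let $\ell\le2$. Put $\phi(x)=e^{-|x|^2}$ and $\phi_j(x)=j^{-1}\sum_{i=j+1}^{2j}\phi(2^{-i}x)$. A direct computation gives $\int|\nabla\phi_j|^2\le C/j$, and $\phi_j\phi\to\phi$ in the Schwartz space. All these functions have nonnegative Fourier transforms. So for $\eta>0$,
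\[
\langle\gamma,(\phi_j+\eta\phi)^2\rangle\ge2\eta\langle\gamma,\phi_j\phi\rangle .
\]
If \eqref{hardy} held, letting $j\to\infty$ would give $2\eta\langle\gamma,\phi\rangle\le C\eta^2\int|\nabla\phi|^2$ for all $\eta>0$. This is impossible, because $\langle\gamma,\phi\rangle>0$.
\end{proof}

When \eqref{hardy} fails, $m(p)>0$ for all $p>1$, and so $p_c\le1$. By scaling, it fails for the Riesz kernels $|x|^{-\alpha}$ with $0<\alpha<\min(2,\ell)$.

\begin{remark}\label{rem:phase}
Theorem 1.7 of \cite{HLN} asserts that, under (H.2), phase transition requires $\int|\xi|^{-2}\mu(d\xi)<\infty$. For $\gamma(x)=(1+|x|^2)^{-1}$ and $\ell\ge3$ this integral diverges, while \eqref{hardy} holds by Hardy's inequality.

Theorem 1.8 of \cite{HLN} gives a sufficient condition for phase transition under (H.1). The spectral density $\min(\xi^2,1)$ satisfies its assumptions, but there is no phase transition when $\ell=1$. The proofs above use neither of these two statements.
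\end{remark}

\begin{remark}
Remark 8.2(iii) of \cite{HLN} records a conjecture of X. Chen \cite{XC}: if $\gamma$ is homogeneous of degree $-\alpha$, then $\cE_n(\gamma)=n(n^{2/(2-\alpha)}-1)\tilde\cE$ for a constant $\tilde\cE$. This fails for $\gamma(x)=1/|x|$ in $\RR^3$. By \eqref{E2}, $\cE_2(\gamma)=1/4$, the ground state energy of hydrogen, which would force $\cE_n(\gamma)=n(n^2-1)/24$. However, taking $\phi^2=g_s^{\otimes n}$ in \eqref{En} gives
\[
\cE_n(\gamma)\ge\sup_{s>0}\frac n2\Big(\frac{n-1}{\sqrt{\pi s}}-\frac3{4s}\Big)=\frac{n(n-1)^2}{6\pi},
\]
which is larger for every $n\ge9$.
\end{remark}

\section{Appendix}
The following lemma is an instance of the John--Nirenberg argument for additive functionals. It replaces Khasminskii's lemma, which requires a nonnegative potential.

\begin{lemma}\label{lem:JN}
Assume \emph{(S)}. For all $\lambda\in\RR$ and $T>0$,
\[
\sup_{\ep>0}\ \sup_{x\in\RR^\ell}\ \sup_{t\le T}\ \EE\exp\Big\{\lambda\int_0^t\gamma_\ep(x+\sqrt2B_s)\,ds\Big\}<\infty .
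\]
\end{lemma}
\begin{proof}
Let $A_t$ denote the integral, and put $\mu_\ep=e^{-\ep|\xi|^2}\mu$. With $V$ as in \eqref{V},
\[
\EE A_t^2=\frac2{(2\pi)^{2\ell}}\int_{0<r<s<t}\iint e^{i(\xi+\eta)\cdot x}e^{-r|\xi+\eta|^2-(s-r)|\xi|^2}\mu_\ep(d\xi)\mu_\ep(d\eta)\,dr\,ds\le2V(t),
\]
uniformly in $x$ and $\ep$. The function $V$ is increasing, and $V(t)\to0$ as $t\downarrow0$ by dominated convergence. Choose $t_0$ so that $a=4\sqrt{2V(t_0)}$ satisfies $|\lambda|a\le1$.

Let $\tau$ be the first time at which $|A|=a$. By Chebyshev's inequality and the strong Markov property,
\[
\tfrac34\PP(\tau\le t_0)\le\PP(|A_{t_0}|\ge a/2)\le\tfrac14 .
\]
So $\PP(\tau\le t_0)\le1/3$ for every starting point. Iterating gives $\PP(\sup_{t\le t_0}|A_t|\ge ja)\le3^{-j}$, and hence
\[
\EE\exp\Big\{|\lambda|\sup_{t\le t_0}|A_t|\Big\}\le\sum_{j\ge0}e^{j+1}3^{-j}<\infty .
\]
The Markov property extends the bound from $[0,t_0]$ to $[0,T]$.
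\end{proof}

\end{document}
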